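\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\DHJ}{DHJ}

\newtheorem{thm}{Theorem}
\newtheorem{result}{Result}[section]
\newtheorem{lem}[result]{Lemma}
\newtheorem{prp}[result]{Proposition}
\newtheorem{cor}[result]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[result]{Remark}

\title[Corners and ExactlyN with many players]{Lower bounds for high-dimensional corners, and ExactlyN with many players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct dense corner-free subsets of $[N]^k$ for $N$ as large as $\exp\exp(ck^2)$. As a result, the number-on-forehead problem ExactlyN on $n$-bit inputs has polylogarithmic deterministic cost with only $O(\sqrt{\log n})$ players.
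\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, $[N]$ stands for the set $\{1,\dots,N\}$, and $e_1,e_2,\dots$ are the standard basis vectors.

A \textit{corner} in $\Z^k$ is a set $\{x,x+de_1,\dots,x+de_k\}$ with $d\neq0$. Let $\delta_k(N)$ be the largest density of a subset of $[N]^k$ containing no corner. Furstenberg and Katznelson \cite{FK78} proved that $\delta_k(N)\to0$ for each fixed $k$. Hypergraph regularity makes this effective \cite{gowers}, and for $k=2$ a quasipolynomial bound is known \cite{JLLOS}. In the other direction, the progression-free sets of Behrend \cite{behrend} and Rankin \cite{rankin} give
\[\delta_k(N)\ge\exp\left(-O_k\big((\log N)^{1/\lceil\log_2(k+1)\rceil}\big)\right),\]
and later work has improved the implied constant \cite{LS,green,HPSSS}. If the density must stay bounded away from zero as $k$ grows, then the constructions we know of in the literature reach only $N=k^{O(k)}$ (see \cite{ET,FH,openai}).

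The same question can be asked in terms of communication. In the problem \textit{ExactlyN} of Chandra, Furst and Lipton \cite{CFL}, there are $k$ players and inputs $x_1,\dots,x_k\in\{0,\dots,N\}$. Player $i$ sees every input except $x_i$, and the players must decide whether $x_1+\dots+x_k=N$. Let $\cc_k(N)$ be the number of bits they need to broadcast in the best deterministic protocol, and put $n=\log_2N$. The known upper bounds \cite{CFL,HPSSS} have a main term of order
\[t2^{t/2}n^{1/t},\qquad t=\lceil\log_2k\rceil.\]
This is $n^{\Omega(1/\log\log n)}$ for $k\le\log n$, and it is $\exp(\Omega(\sqrt{\log n}))$ whatever the value of $k$.

This leaves open whether ExactlyN stays hard when there are many players. Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS} put the problem forward as a testing ground for lower bound methods, recalling that lower bounds for $k>\log n$ would have consequences for circuit complexity. They also point out that efficient protocols may exist. We show that efficient protocols do exist, and that they appear long before $k$ reaches $\log n$.

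\begin{thm}\label{main}
There is an absolute constant $C$ such that, for $N\ge16$ and $k\ge C\sqrt{\log\log N}$,
\[\delta_k(N)\ge\exp\left(-C\left(1+\frac{\log\log N}{k}\right)^3\right).\]
In the same range, with $n=\log_2N$, we have
\[\cc_k(N)=O\left(\log n+\left(\frac{\log n}{k}\right)^3\right).\]
\end{thm}

\begin{rmk}
Thus $O(\sqrt{\log n})$ players can solve ExactlyN with $O((\log n)^{3/2})$ bits. With that many players, the generalized inner product still needs $n^{1-o(1)}$ bits \cite{BNS}. The closest earlier result is due to Ada, Chattopadhyay, Fawzi and Nguyen \cite{ACFN}. They treat the analogue of ExactlyN in $\mathbb F_2^n$, where there are no carries, and reach polylogarithmic cost with about $\log_2n$ players. Theorem~\ref{main} says nothing about fixed $k$, and we do not know whether $\sqrt{\log n}$ players are necessary.
\end{rmk}

The construction also applies to the density Hales--Jewett theorem \cite{FK91}. Let $\DHJ(k,\delta)$ be the least $N_0$ such that, for all $N\ge N_0$, each subset of $[k]^N$ of density at least $\delta$ contains a combinatorial line. The lower bound of Polymath \cite{polymath} rests on Rankin's sets, and Shraibman \cite{shraibman} asked for a better one. We obtain one for large alphabets.

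\begin{cor}\label{dhj}
There is an absolute constant $c>0$ such that, for $k\ge1/c$ and $e^{-k^3}\le\delta\le c$,
\[\DHJ(k,\delta)\ge\exp\exp\left(ck(\log(1/\delta))^{1/3}\right).\]
\end{cor}

In particular, for every constant $B$ there is a fixed $\delta>0$ with $\DHJ(k,\delta)>\exp(B^k)$ for all large $k$.

Our approach resembles Hunter's construction for multicolor van der Waerden numbers \cite{hunter}. There, a structured rule deals with everything outside a sparse exceptional set, and independent random shifts inside a direct product stop that set from doing harm. In our setting the structured rule is a function on a torus whose second differences are nonnegative outside an exponentially sparse set. We add up exponentially many independently shifted copies of it. This forces the difference $d$ of every surviving corner into a Bohr set of rank $e^{\Omega(k)}$, at a cost in density that does not depend on $k$. We then use inner products to replace $d$ by integers with $e^{\Omega(k)}$ times fewer digits. The two steps can be repeated $\Omega(k)$ times, which accounts for the exponent $k^2$.

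\begin{rmk}
Several ingredients have precedents. The function in Section~\ref{mach} is built from a classical Riesz product. It can be seen as a continuous version of Grolmusz's use of a column pattern that is missing from the input \cite{grolmusz}, which also underlies \cite{ACFN}. Detecting a vector by its squared length is Behrend's idea, and inner products between different coordinates were used by Beker \cite{beker} to avoid skew corners. The passage from colorings to protocols is from \cite{CFL}.
\end{rmk}

\section{Preliminaries}\label{prelim}

From now on all implied constants are absolute, and $\log$ is the natural logarithm. Let $\T=\R/\Z$, and let $\|\beta\|$ be the distance from $\beta\in\T$ to $0$. Probabilities and expectations on $\T^s$ refer to the uniform measure.

It is convenient to drop the base point of a corner. A \textit{simplex} in $\Z^k$ is a tuple $P=(P_1,\dots,P_k)$ with $P_i=x+de_i$, where $x\in\Z^k$ and $d\neq0$. It \textit{lies in} $A$ if every $P_i$ belongs to $A$, and $A$ is \textit{simplex-free} if no simplex lies in it. A simplex-free set contains no corner.

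Suppose that $P$ lies in $A$, that $I\subset[k]$ has at least two elements, and that $\Phi:A\to\Z^I$ is any map. We say that $\Phi$ has \textit{gap} $u\in\Z$ on $P$ if there is some $z\in\Z^I$ with
\[\Phi(P_i)=z+ue_i\qquad\text{for all }i\in I.\]
The gap is unique if it exists, and it may be zero. Nothing is required of $\Phi(P_i)$ when $i\notin I$.

\subsection{Basic facts}

Several maps can be packed into one.

\begin{lem}\label{pack}
Let $R\ge2$ be an integer. Suppose that $\Lambda_0,\dots,\Lambda_{r-1}:A\to\Z^I$ have gaps $u_0,\dots,u_{r-1}$ on $P$, each of absolute value less than $R$. Then $\sum_jR^j\Lambda_j$ has a gap $u$ on $P$ with $|u|<R^r$, and $u=0$ only if every $u_j$ is zero.
\end{lem}
\begin{proof}
The gap is $u=\sum_jR^ju_j$, so $|u|\le R^r-1$. If $j$ is minimal with $u_j\neq0$, then $R^{j+1}$ does not divide $u$.
\end{proof}

Next, a standard sampling argument gives a short list of characters that detects every point of $\T^D$ not too close to the origin.

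\begin{lem}\label{chars}
Let $D\ge10$ and $m\ge12D^2$ be integers. There are $\xi_1,\dots,\xi_m\in\Z^D$ such that every $\beta\in\T^D$ with $\max_t\|\beta_t\|\ge2^{-D}$ satisfies
\[\sum_{r=1}^m\big(1-\cos(2\pi\,\xi_r\cdot\beta)\big)\ge\frac m{60}.\]
\end{lem}
\begin{proof}
Choose the $\xi_r$ independently and uniformly from $\{0,\dots,2^D-1\}^D$. Fix $\beta$ and $t$ with $\|\beta_t\|\ge2^{-D}$. Repeated doubling gives some $0\le i<D$ with $\|2^i\beta_t\|\ge1/4$. Flipping the binary digit of weight $2^i$ in the $t$-th entry of $\xi_r$ changes $\xi_r\cdot\beta$ by $\pm2^i\beta_t$. Hence $\|\xi_r\cdot\beta\|\ge1/8$ with probability at least $1/2$. By Hoeffding's inequality, this happens for at least $m/4$ indices $r$, except with probability at most $e^{-m/8}$.

Cut $\T^D$ into $4^{D^2}$ cubes of side $4^{-D}$. From each cube that contains a point $\beta$ as in the statement, select one such point. Since $4^{D^2}e^{-m/8}<1$, some choice of the $\xi_r$ works for all selected points. Within a cube, $\xi_r\cdot\beta$ varies by at most $D2^{-D}\le1/16$. So for every $\beta$ in the statement, at least $m/4$ indices have $\|\xi_r\cdot\beta\|\ge1/16$. It remains to note that $1-\cos(\pi/8)>1/15$.
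\end{proof}

\section{General machinery}\label{mach}

We begin with the function that will be shifted. For $z\in\T^s$ and $S\subset[s]$, put $c_S(z)=\prod_{l\in S}\cos(2\pi z_l)$. Define
\[\Pi_\lambda(z)=\prod_{l=1}^s\big(1+\lambda\cos(2\pi z_l)\big)=\sum_{S\subset[s]}\lambda^{|S|}c_S(z),
\qquad
G(z)=\log5+\sum_{S\neq\emptyset}\frac{c_S(z)}{|S|}.\]
The constant $\log5$ only serves to tidy the proof of Lemma~\ref{sparse}. For $\beta\in\T$, write
\[\Delta_\beta G(z)=\sum_{l=1}^s\big(G(z+\beta e_l)+G(z-\beta e_l)-2G(z)\big).\]

\begin{lem}\label{identity}
For all $z\in\T^s$ and $\beta\in\T$,
\[\Delta_\beta G(z)=2\big(1-\cos(2\pi\beta)\big)\big(1-\Pi_1(z)\big).\]
\end{lem}
\begin{proof}
The addition formula for the cosine gives $\Delta_\beta c_S=-2|S|(1-\cos(2\pi\beta))c_S$. Divide by $|S|$ and sum over $S\neq\emptyset$, using $\sum_{S\neq\emptyset}c_S=\Pi_1-1$.
\end{proof}

As $\Delta_\beta G$ has mean zero, it cannot be positive everywhere. However, the exceptional set is exponentially sparse. We also need a second moment bound off this set. The factor $s^{-2}$ in that bound is what will make our densities independent of $k$.

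\begin{lem}\label{sparse}
Let $s$ be sufficiently large and put $K=2000$. There are a real number $M\ge e^{s/40}$ and a closed set $\Omega\subset\T^s$ such that:
\begin{enumerate}[label={(\arabic*)}]
\item\label{1a} $\Delta_\beta G(z)\ge1-\cos(2\pi\beta)$ for all $z\in\Omega$ and $\beta\in\T$;
\item\label{2a} $\P(z\notin\Omega)\le1/(4M)$;
\item\label{3a} $\E[G^2\one_\Omega]\le K^2M/s^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $G=G_0+G_1$, where
\[G_0=\sum_{S\neq\emptyset}\frac{5^{-|S|}}{|S|}c_S,\qquad G_1=\int_{1/5}^1\Pi_\lambda\,\frac{d\lambda}\lambda.\]
The functions $c_S$ are orthogonal and $\E c_S^2=2^{-|S|}$. So $\E G_0^2\le(1+1/50)^s\le e^{s/50}$. Also $G_1>0$ and $\E G_1=\log5<2$.

We truncate $G_1$ at a level found by pigeonholing. For any $y>0$, the sum of $\min\{y^2/T,T\}$ over all powers of two $T$ is at most $4y$, as it splits into two geometric series. Therefore
\[\sum_T\E\min\{G_1^2/T,T\}\le8.\]
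At least $s/40$ powers of two lie in $[e^{s/40},e^{s/20}]$. So one such $T$ has $\E\min\{G_1^2/T,T\}\le320/s$, which implies
\[\P(G_1>T)\le\frac{320}{sT},\qquad\E[G_1^2\one_{G_1\le T}]\le\frac{320T}s.\]
Set $M=sT/K$ and $\Omega=\{z:G_1(z)\le T,\ \Pi_1(z)\le1/2\}$. Then $M\ge e^{s/40}$ once $s\ge K$, and \ref{1a} follows from Lemma~\ref{identity}.

Since $\int_0^1\sqrt{1+\cos(2\pi y)}\,dy=2\sqrt2/\pi<e^{-1/10}$, Markov's inequality gives
\[\P(\Pi_1>1/2)\le\sqrt2\,\E\Pi_1^{1/2}\le\sqrt2e^{-s/10}\le\frac1{sT}\]
for large $s$. Hence $\P(z\notin\Omega)\le321/(sT)\le1/(4M)$, proving \ref{2a}. Finally, for large $s$,
\[\E[G^2\one_\Omega]\le2e^{s/50}+\frac{640T}s\le\frac{KT}s=\frac{K^2M}{s^2}.\qedhere\]
\end{proof}

We now fix parameters for this section and the next. Let $k$ be sufficiently large, let $h$ be an integer with $1\le h\le k/3000$, and put
\[g=2h+2,\qquad s=\lfloor k/6\rfloor,\qquad D=\lfloor e^{k/1000}\rfloor.\]
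Note that $2^g\le16^h\le e^{k/1000}$. Choose disjoint \textit{blocks} $B_1,\dots,B_g\subset[k]$, each of size $\lfloor k/g\rfloor$. For $J\subset[g]$, let
\[I_J=\bigcup_{a\in[g]\setminus J}B_a.\]
We also fix a finitely supported probability measure $\mu$ on $\Z^k$.

Let $A\subset\Z^k$ be finite, let $0\le j\le h$, and let $L>0$ be real. A \textit{system of depth $j$ and length $L$} on $A$ is a family of maps
\[\Phi_J:A\to\Z^{I_J}\qquad(J\subset[g],\ |J|\le j)\]
with the following property. On every simplex $P$ lying in $A$, each $\Phi_J$ has a gap $d_J(P)$ with $|d_J(P)|<2^L$, and at least one of these gaps is nonzero. A system on $A$ restricts to a system on any subset of $A$.

Here is the random shift argument. It places all the gaps in a prescribed Bohr set of rank $D$.

\begin{thm}\label{bohr}
Suppose that $A$ carries a system of depth at most $h$, and let $\alpha\in\T^D$. Then there is $A'\subset A$ with $\mu(A')\ge e^{-O(h^2)}\mu(A)$ such that every simplex $P$ lying in $A'$ satisfies
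\[\|\alpha_td_J(P)\|<2^{-D}\qquad\text{for all $J$ and all $t\in[D]$}.\]
\end{thm}
\begin{proof}
Take $M$ and $\Omega$ from Lemma~\ref{sparse}, and put $m=\lfloor M/2^g\rfloor$. Since $1/240-1/1000>2/1000$, we have $m\ge12D^2$ for large $k$. Take $\xi_1,\dots,\xi_m$ from Lemma~\ref{chars}, and set $\theta_r=\xi_r\cdot\alpha\in\T$. Below, $J$ ranges over the index sets of the system.

\smallskip
\textit{The shifted functions.} For each $J$, choose some $a_J\in[g]\setminus J$. The set $I_J\setminus B_{a_J}$ is a union of at least $h+1$ blocks, so it has at least $k/2-(h+1)\ge2s$ elements. Choose distinct $i_1,i_1',\dots,i_s,i_s'$ in it (depending on $J$), and define $\Psi_J:A\to\Z^s$ by
\[\Psi_J(y)_l=\Phi_J(y)_{i_l}-\Phi_J(y)_{i_l'}.\]
For each $J$ and each $r\in[m]$, pick a shift $\rho_{J,r}\in\T^s$, uniformly and independently. Put
\[Z_{J,r}(y)=\theta_r\Psi_J(y)+\rho_{J,r}\in\T^s,\qquad F_J(y)=\sum_{r=1}^mG(Z_{J,r}(y)).\]
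For $a\in[g]$, define
\[H_a=\sum_J\gamma_{J,a}F_J,\qquad\text{where}\quad
\gamma_{J,a}=\begin{cases}0&\text{if }a\in J,\\-(g-|J|-1)&\text{if }a=a_J,\\1&\text{otherwise.}\end{cases}\]
We have $|\gamma_{J,a}|\le g$ and $\sum_a\gamma_{J,a}=0$. In particular, $H_1+\dots+H_g=0$ identically.

\smallskip
\textit{The set $A'$.} Fix $y\in A$. The points $Z_{J,r}(y)$ are independent and uniform, and there are at most $2^gm\le M$ of them. By Lemma~\ref{sparse}\ref{2a}, they all lie in $\Omega$ with probability at least $3/4$.

Define $\widetilde H_a$ like $H_a$, with $G\one_\Omega$ in place of $G$. The mean $\nu_a$ of $\widetilde H_a(y)$ does not depend on $y$. By independence and Lemma~\ref{sparse}\ref{3a}, its variance is at most $g^2K^2M^2/s^2$. Put $W=2g^2KM/s$. Chebyshev's inequality gives
\[\P\big(|\widetilde H_a(y)-\nu_a|>W\big)\le\frac1{4g}.\]

Call $y$ \textit{typical} if every $Z_{J,r}(y)$ lies in $\Omega$ and $|H_a(y)-\nu_a|\le W$ for every $a$. The first condition implies $H_a(y)=\widetilde H_a(y)$, so $y$ is typical with probability at least $1/2$. Fix shifts for which the typical points have measure at least $\mu(A)/2$.

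Cover each interval $[\nu_a-W,\nu_a+W]$ by disjoint half-open intervals of length $m/(60k)$. As $k=O(s)$ and $M=O(2^gm)$, we need only $1+O(kW/m)=O(g^22^g)$ of them. Sort the typical points by which intervals contain $H_1(y),\dots,H_g(y)$. This gives $e^{O(h^2)}$ classes, and we let $A'$ be one of largest measure.

\smallskip
\textit{Simplices in $A'$.} Let $P$ lie in $A'$, write $d_J=d_J(P)$, and consider
\[\Sigma=\sum_{a=1}^g\sum_{i\in B_a}H_a(P_i).\]
The blocks have equal size and $\sum_aH_a(P_1)=0$. Hence
\begin{equation}\label{upper}
\Sigma=\sum_{a=1}^g\sum_{i\in B_a}\big(H_a(P_i)-H_a(P_1)\big)<k\cdot\frac m{60k}=\frac m{60}.
\end{equation}

Now fix $J$. Since $\Phi_J$ has gap $d_J$, there is $\psi\in\Z^s$ such that
\[\Psi_J(P_{i_l})=\psi+d_Je_l,\qquad\Psi_J(P_{i_l'})=\psi-d_Je_l\qquad(l\in[s]),\]
while $\Psi_J(P_i)=\psi$ for all other $i\in I_J$. In particular $z_{J,r}:=\theta_r\psi+\rho_{J,r}$ equals $Z_{J,r}(P_i)$ for every $i\in B_{a_J}$, and so $z_{J,r}\in\Omega$. By the choice of the coefficients $\gamma_{J,a}$, the contribution of $F_J$ to $\Sigma$ is
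\[\sum_{r=1}^m\ \sum_{i\in I_J\setminus B_{a_J}}\big(G(Z_{J,r}(P_i))-G(z_{J,r})\big)=\sum_{r=1}^m\Delta_{\theta_rd_J}G(z_{J,r}).\]
Lemma~\ref{sparse}\ref{1a} therefore gives
\[\Sigma\ge\sum_J\sum_{r=1}^m\big(1-\cos(2\pi\,\xi_r\cdot(d_J\alpha))\big).\]
Every term here is nonnegative. If $\|\alpha_td_J\|\ge2^{-D}$ for some $J$ and $t$, then Lemma~\ref{chars} yields $\Sigma\ge m/60$, contradicting \eqref{upper}.
\end{proof}

\section{A compression trick}\label{trick}

We now shorten a system by giving up one more block. As in \cite{hunter}, we work in a direct product of cyclic groups whose orders are powers of distinct primes. Theorem~\ref{bohr} makes each gap small in every factor, and one more random shift lets us treat the residues as vectors in $\Z^D$.

\begin{lem}\label{compress}
Suppose that $A$ carries a system of depth $j<h$ and length $L\ge D^2$. Then some $A''\subset A$ with $\mu(A'')\ge e^{-O(h^2)}\mu(A)$ carries a system of depth $j+1$ and length $L/\sqrt D$.
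\end{lem}
\begin{proof}
Put $\ell=L/D\ge D$ and $\eta=2^{-D}$. For $t\in[D]$, let $q_t$ be the least power of the $t$-th prime that is at least $2^\ell$. By Bertrand's postulate that prime is at most $2^t$, so $2^\ell\le q_t\le2^{2\ell}$.

Apply Theorem~\ref{bohr} with $\alpha_t=1/q_t$ to obtain $A'$. For every simplex $P$ in $A'$ and every $J$ with $|J|\le j$, there is then a vector $b_J=b_J(P)\in\Z^D$ with
\[b_{J,t}\equiv d_J(P)\pmod{q_t},\qquad|b_{J,t}|<\eta q_t.\]
The $q_t$ are pairwise coprime and their product is at least $2^L>|d_J(P)|$. So $b_J\neq0$ whenever $d_J(P)\neq0$.

\smallskip
\textit{Lifting to $\Z^D$.} Choose $\sigma_t\in\Z/q_t\Z$ uniformly at random for each $t$. For $y\in A'$ and $l\in I_J$, let $v_{J,l}(y)\in\Z^D$ be the vector whose $t$-th entry is the representative of $\Phi_J(y)_l+\sigma_t$ in $\{0,\dots,q_t-1\}$. Call $y$ \textit{safe} if this entry lies in $[\eta q_t,(1-\eta)q_t]$ for all $J$, $l$ and $t$.

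At most $2\eta q_t+1\le3\eta q_t$ residues fall outside that interval. Hence a given $y$ is unsafe with probability at most $3\eta\cdot2^gkD$, which is below $1/2$ for large $k$. Fix the $\sigma_t$ so that the set $A''$ of safe points has $\mu(A'')\ge\mu(A')/2$.

Let $P$ lie in $A''$. For $l\in I_J$, the vector $v_{J,l}(P_i)$ is the same for all $i\in I_J\setminus\{l\}$; call it $\bar v_{J,l}$. The $t$-th entries of $v_{J,l}(P_l)$ and $\bar v_{J,l}+b_J$ are congruent modulo $q_t$. By safety both lie in $[0,q_t)$, so they are equal. Thus
\begin{equation}\label{lift}
v_{J,l}(P_i)=\bar v_{J,l}+\one_{i=l}\,b_J\qquad(i,l\in I_J).
\end{equation}

\smallskip
\textit{The new maps.} For each $J$ with $|J|\le j$ we define maps of two kinds on $A''$. First, for $a\in[g]\setminus J$ and $p\in B_a$, let
\[\Lambda_{J,p}(y)=\big(\langle v_{J,p}(y),v_{J,l}(y)\rangle\big)_{l\in I_{J\cup\{a\}}}.\]
If $i\in I_{J\cup\{a\}}$ then $i\neq p$, so $v_{J,p}(P_i)=\bar v_{J,p}$. By \eqref{lift}, the map $\Lambda_{J,p}$ has gap $u_{J,p}=\langle\bar v_{J,p},b_J\rangle$ on $P$.

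Second, put $V_J(y)=\sum_{p\in I_J}v_{J,p}(y)$, and let
\[\Lambda_{J,*}(y)=\big(\langle V_J(y),v_{J,l}(y)\rangle\big)_{l\in I_J}.\]
By \eqref{lift}, $V_J(P_i)$ equals $\bar V_J:=b_J+\sum_{p\in I_J}\bar v_{J,p}$ for every $i\in I_J$. So $\Lambda_{J,*}$ has gap $u_{J,*}=\langle\bar V_J,b_J\rangle$ on $P$.

These gaps satisfy
\[u_{J,*}-\sum_{p\in I_J}u_{J,p}=\langle b_J,b_J\rangle.\]
Some $b_J$ is nonzero, so at least one of the new gaps is nonzero. Moreover, the $t$-th entries of $\bar v_{J,p}$ and $\bar V_J$ lie in $[0,kq_t)$. So each new gap has absolute value at most $kD\eta2^{4\ell}<2^{4\ell}$.

\smallskip
\textit{Packing.} Let $|J'|\le j+1$. The new maps with values in $\Z^{I_{J'}}$ are the $\Lambda_{J'\setminus\{a\},p}$ with $a\in J'$ and $p\in B_a$, together with $\Lambda_{J',*}$ if $|J'|\le j$. There are at most $k+1$ of them. Combine them into one map $\Phi'_{J'}$ by Lemma~\ref{pack}, with $R=\lceil2^{4\ell}\rceil$. On each simplex in $A''$, the gaps of the maps $\Phi'_{J'}$ are not all zero, and their absolute values are less than
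\[R^{k+1}\le2^{6k\ell}\le2^{L/\sqrt D},\]
since $6k\le\sqrt D$ for large $k$. These maps form the required system.
\end{proof}

\section{Proof of Theorem 1}

All our results come from the following statement. We allow an arbitrary measure so that it applies equally to boxes, to subsets of a hyperplane, and to words.

\begin{prp}\label{workhorse}
There is an absolute constant $C_0$ such that the following holds for all sufficiently large $k$. Let $h$ and $N$ be positive integers with $h\le k/3000$ and $\log N\le e^{hk/3000}$. Then for every probability measure $\mu$ on $\{0,\dots,N\}^k$, there is a simplex-free set $A$ with $\mu(A)\ge e^{-C_0h^3}$.
\end{prp}
\begin{proof}
We use the parameters of Section~\ref{mach}. For $0\le j\le h$, put $L_j=D^{2+(h-j)/2}$. As $D\ge e^{k/1500}$, we have $L_0\ge D^2e^{hk/3000}>\log_2N$. So the coordinate projection to $\Z^{I_\emptyset}$ is a system of depth $0$ and length $L_0$ on $A_0=\{0,\dots,N\}^k$.

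Apply Lemma~\ref{compress} $h$ times. We get sets $A_0\supset A_1\supset\dots\supset A_h$, where $A_j$ carries a system of depth $j$ and length $L_j$, and $\mu(A_h)\ge e^{-O(h^3)}$. Then apply Theorem~\ref{bohr} to $A_h$ with $\alpha_t=2^{-Dt}$. This gives $A\subset A_h$ with $\mu(A)\ge e^{-O(h^3)}$.

Suppose that a simplex lies in $A$. It has a gap $u$ with $0<|u|<2^{D^2}$ and $\|2^{-Dt}u\|<2^{-D}$ for all $t\in[D]$. If $2^{D(t-1)}$ divides $u$, then $2^{-Dt}u$ is a multiple of $2^{-D}$, and so it must be an integer. By induction $2^{D^2}$ divides $u$, which is impossible. Hence $A$ is simplex-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\tau=\log\log N\ge1$. Suppose that $k\ge C_1\sqrt\tau$, where $C_1$ is a large absolute constant, and let $h=\lceil3000\tau/k\rceil$. Then $k$ is large, $\log N\le e^{hk/3000}$, and
\[h\le1+3000k/C_1^2\le k/3000.\]
So Proposition~\ref{workhorse} applies. Taking $\mu$ uniform on $[N]^k$ gives $\delta_k(N)\ge e^{-C_0h^3}$, which is the first claim.

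For the second claim, we may assume that $k\le k_0:=\lceil C_1\tau\rceil$. Indeed, if $k>k_0$, then the first $k_0$ players can treat $x_{k_0}+\dots+x_k$ as the input of player $k_0$. The protocol below works for arbitrary integer inputs, and with $k_0$ players it costs $O(\tau)$ bits.

Let $Y$ be the set of points of $\{0,\dots,N\}^k$ whose coordinates sum to $N$. Repeatedly apply Proposition~\ref{workhorse} to the uniform measure on the part of $Y$ not yet covered. This partitions $Y$ into $r$ simplex-free classes, where
\[r\le1+e^{C_0h^3}\log|Y|\le1+e^{C_0h^3}k\log(N+1).\]
Given the input $x$, let $d=N-\sum_lx_l$ and $P_i=x+de_i$. Player $i$ knows $P_i$, because its $i$-th coordinate is $N-\sum_{l\neq i}x_l$. Player $1$ announces the class of $P_1$, or rejects if $P_1\notin Y$. Every other player $i$ then says whether $P_i$ lies in that class, and the players accept if all of them agree.

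If $d=0$, then every $P_i$ equals $x$, and the players accept. If $d\neq0$, then $(P_1,\dots,P_k)$ is a simplex, so they reject. The cost is $O(\log(r+1)+k)=O(h^3+\tau)$. As $\tau\le\log n$ and $h=O(1+\tau/k)$, this is the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dhj}]
We may assume that $C_0\ge3000^3$, and we take $c\le e^{-C_0}$ sufficiently small. Put
\[h=\left\lfloor(\log(1/\delta)/C_0)^{1/3}\right\rfloor,\qquad N=\left\lfloor\exp(e^{hk/3000})\right\rfloor,\]
so that $1\le h\le k/3000$. Let $\pi:[k]^N\to\{0,\dots,N\}^k$ record how often each letter occurs in a word. A combinatorial line with $d\ge1$ variable positions is sent by $\pi$ to a simplex with difference $d$.

Apply Proposition~\ref{workhorse} to the image under $\pi$ of the uniform measure. The preimage of the resulting set contains no combinatorial line, and has density at least $e^{-C_0h^3}\ge\delta$. Thus $\DHJ(k,\delta)\ge N+1>\exp(e^{hk/3000})$. Since $h\ge\frac12(\log(1/\delta)/C_0)^{1/3}$, the corollary follows.
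\end{proof}

\end{document}
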